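\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.2in, centering]{geometry}
\usepackage{amsmath,amssymb,mathtools,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\qq}{\mathbf{q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}
\usepackage{hyperref}

\begin{document}
\title{Near-optimal essential spectral gaps for Schottky manifolds}
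\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{58J50 (primary) 42B10, 28A80 (secondary)}
\keywords{Resonances, Fractal uncertainty principle, Random Cantor sets, Schottky groups}

\begin{abstract}
Jakobson and Naud conjectured that the essential spectral gap of a convex co-compact hyperbolic surface is located at $\re s=\delta/2$, where $\delta$ is the dimension of the limit set. We prove that a gap of nearly this size occurs for $\delta$ close to any prescribed number in $(0,1)$. More precisely, given a Schottky manifold of any dimension and $\epsilon>0$, a small random deformation of a suitable finite cover has, with high probability, only finitely many resonances in $\re s\geq\delta/2+\epsilon$. Its limit set satisfies the fractal uncertainty principle with an exponent within $\epsilon$ of the largest possible one. The proof adapts the method that {\L}aba, Wang and Ryou used to obtain near-optimal restriction estimates for random Cantor sets.
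\end{abstract}
\maketitle

\section{Introduction}
Let $\Gamma\backslash\bH^{d+1}$ be a non-compact convex co-compact hyperbolic manifold with $\Gamma$ non-elementary. Let $\Lambda_\Gamma\subset\bS^d$ be the limit set and $\delta\in(0,d)$ its Hausdorff dimension. The resolvent $(-\Delta-s(d-s))^{-1}$ continues meromorphically to the complex plane \cite{MM87}, and its poles are called \textit{resonances}. The \textit{essential spectral gap} is measured by
\begin{equation*}
    G(\Gamma)=\inf\{t\in\bR:\ \text{there are finitely many resonances with } \re s\geq t\}.
\end{equation*}
The classical bound is $G(\Gamma)\leq\min(\delta,d/2)$, where the first term comes from Patterson--Sullivan theory \cite{Pat76,Sul79}. For surfaces, Jakobson and Naud \cite{JN12} conjectured that
\begin{equation}\label{JN}
    G(\Gamma)=\delta/2,
\end{equation}
and they proved that $G(\Gamma)\geq\delta/2-\delta^2$.

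One can bound $G(\Gamma)$ through harmonic analysis on the limit set. We write $\cN_rX$ for the closed $r$-neighborhood of a set $X$. For $0<h<1$ and a smooth function $\chi$ on $\bS^d\times\bS^d$ supported away from the diagonal, put
\begin{equation*}
    \mathcal B_\chi v(y)=(2\pi h)^{-d/2}\int_{\bS^d}|y-y'|^{2i/h}\chi(y,y')v(y')\,dy'.
\end{equation*}
We say that $\Lambda_\Gamma$ satisfies the \textit{fractal uncertainty principle with exponent $\beta$} if for each $\epsilon>0$ there is $\rho\in(0,1)$ such that, for all $C_0>0$ and all $\chi$,
\begin{equation}\label{FUP}
    \norm{\one_{\cN_r\Lambda_\Gamma}\,\mathcal B_\chi\,\one_{\cN_r\Lambda_\Gamma}}_{L^2\to L^2}\leq Ch^{\beta-\epsilon},\qquad r=C_0h^\rho,
\end{equation}
with $C$ independent of $h$. The following theorem is due to Dyatlov and Zahl \cite[Theorem 3]{DZ16}. A second proof for surfaces is given in \cite{DZw20}.
\begin{thm}\label{DZ}
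    If $\Lambda_\Gamma$ satisfies the fractal uncertainty principle with exponent $\beta>0$, then $G(\Gamma)\leq d/2-\beta$.
\end{thm}
Testing \eqref{FUP} on the indicator of a ball of radius $ch$ shows that $\beta\leq(d-\delta)/2$ for every $\Gamma$. As observed in \cite{DZ16}, this extreme value corresponds to \eqref{JN}.

The known upper bounds are close to the classical one. For surfaces, Naud \cite{Nau05} proved that $G(\Gamma)<\delta$. Bourgain and Dyatlov showed that the improvement can be taken to depend only on $\delta$ \cite{BD17}, and that $G(\Gamma)<1/2$ always holds \cite{BD18}. Dyatlov and Zahl \cite{DZ16} used additive energy to obtain an improvement when $\delta$ is near $d/2$. For the uncertainty principle in higher dimensions, see Cohen \cite{Coh25}.

More is known in two related settings. For random covers of a fixed surface, Magee and Naud \cite{MN20} excluded new resonances from any given compact subset of $\re s>3\delta/4$. Calder\'on, Magee and Naud \cite{CMN24} lowered this threshold to $\delta/2$. These results concern bounded frequencies and do not bound $G(\Gamma)$. In fact, a finite cover keeps all the resonances of the base. The second setting is the Fourier transform on Cantor sets which are not limit sets \cite{DJ17}. There the exponent $1/2-3\delta/4$ was obtained for random constructions by Eswarathasan and Han \cite{EH23} and by Han and Salekani \cite{HS24}. Kangabire \cite{Kan} found discrete examples with $\delta\leq 1/2$ and nearly optimal exponent for a dilated Fourier transform.

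This leaves the question of whether the gap predicted by \eqref{JN} can be approached by actual hyperbolic surfaces. To our knowledge, there was no $\delta_0\in(0,1)$ for which one knew surfaces with $\delta\to\delta_0$ and $\limsup G\leq\delta_0/2$. We answer this question for every $\delta_0$.

We use $A\lesssim B$ for $A\leq CB$, and $A\approx B$ when also $B\lesssim A$. Subscripts record further dependence of the constant. The Lebesgue measure of a set $E$ is $|E|$, and $\widehat f(\xi)=\int f(x)\exp(-2\pi ix\cdot\xi)\,dx$. The \textit{spectrum} of $f$ is the support of $\widehat f$.

Our manifolds are built as follows, with details in Section \ref{secCon}. Start from a classical Schottky group $\Gamma_0$. When $d=1$, every orientable surface of the above type arises from such a group \cite{But98}. A finite cover of $\Gamma_0\backslash\bH^{d+1}$ consists of copies of the fundamental domain, glued according to a graph $H$ with $|H|$ vertices. In each copy, we translate each face by an independent random vector of length at most $\eta$ before gluing. This produces a Schottky group $\Gamma_{H,\omega}$, where $\omega$ is the list of translations.
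\begin{thm}\label{M1}
    Let $\Gamma_0$ be a Schottky group acting on $\bH^{d+1}$ whose limit set has dimension $\delta_0$, and let $0<\epsilon<(d-\delta_0)/3$. For every sufficiently small $\eta>0$ there is $c>0$ with the following property. If $H$ has girth $g\geq1/c$, then with probability at least $1-|H|\exp(-\exp(cg))$ the group $\Gamma=\Gamma_{H,\omega}$ satisfies the following.
    \begin{itemize}
        \item[(1)] The dimension $\delta$ of $\Lambda_\Gamma$ obeys $|\delta-\delta_0|\leq\epsilon$.
        \item[(2)] The fractal uncertainty principle holds for $\Lambda_\Gamma$ with exponent $(d-\delta)/2-\epsilon$.
        \item[(3)] We have $G(\Gamma)\leq\delta/2+\epsilon$.
    \end{itemize}
\end{thm}
The probability tends to $1$ along any sequence of covers whose girth grows faster than $\log\log|H|$. Such sequences exist, so we obtain the following.
\begin{cor}\label{M2}
    For every $0<\delta_0<1$ and $\epsilon>0$, there is a convex co-compact hyperbolic surface with $|\delta-\delta_0|<\epsilon$ which has only finitely many resonances in $\re s\geq\delta/2+\epsilon$.
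\end{cor}
The exponent in (2) is optimal up to $\epsilon$. We stress that the manifold depends on $\epsilon$ and that we prove no new lower bound for $G(\Gamma)$. Thus we do not prove \eqref{JN} for any individual surface.

\subsection{Outline of the paper}
We take our strategy from Ryou \cite{Ryo23} and from the earlier work of {\L}aba and Wang \cite{LW18}. They build random Cantor sets out of Bourgain's $\Lambda(p)$-sets \cite{Bou89}, so that a sharp Fourier inequality holds at each step of the construction. They then iterate this inequality through all scales. A constant is lost at each step, which is harmless because the steps are long. In \cite{Ryo23}, the estimate on the line is then transferred to a curved object, the parabola.

There are two obstacles to doing this for a limit set. First, a Schottky group has finitely many parameters, so we cannot make new random choices at every scale. However, in a cover of large girth the parameters are independent for many generations. This makes every small piece of the limit set look like a random Cantor set over a long range of scales, and the iteration needs nothing more. Second, the same random set appears on both sides of \eqref{FUP}. We therefore replace the $\Lambda(p)$ inequality by an $L^2$ inequality that holds simultaneously for \textit{all} spectra of dimension about $\delta$. This uniformity also lets us pass to the curved phase $\log|y-y'|$ with no loss in the exponent.

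In Section \ref{secCon}, we construct $\Gamma_{H,\omega}$ and describe its limit set. In Section \ref{secLoc}, we prove the inequality for one step. We expose the random set scale by scale, as Shmerkin and Suomala do \cite{SS18}. Uniformity in the spectrum comes from Maurey's empirical method \cite{Pis81}, in the spirit of Rudelson and Vershynin \cite{RV08}. In Section \ref{secGlob}, we iterate. Similar iterations appear in \cite{DJ17,BD18}. In Section \ref{secPhase}, we deduce \eqref{FUP}, using the linearization at scale $h^{1/2}$ familiar from \cite{BD18}. Section \ref{secProof} completes the proofs.

\section{The construction of a Schottky group}\label{secCon}
We work in the upper half-space, with boundary $\widehat{\bR}^d=\bR^d\cup\{\infty\}$. Let $\cA$ be a finite set of at least four letters with a fixed-point-free involution $a\mapsto\bar a$. A \textit{Schottky group} $\Gamma_0$ is generated by orientation-preserving M\"obius maps $\gamma_a$, $a\in\cA$, for which there are pairwise disjoint closed balls $D_a\subset\bR^d$ with
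\begin{equation*}
    \gamma_{\bar a}=\gamma_a^{-1},\qquad \gamma_a(\widehat{\bR}^d\setminus\operatorname{int}D_{\bar a})=D_a.
\end{equation*}
Fix these data, and fix $\eta_0>0$ such that the balls $U_a=\cN_{2\eta_0}D_a$ are pairwise disjoint. Implicit constants may depend on these choices, but never on $H$ or $\omega$.

A \textit{covering graph} is a connected graph $H$ whose oriented edges $e$ carry labels $a(e)\in\cA$ subject to two rules. Exactly one edge with each label leaves each vertex, and the reversed edge $\bar e$ has label $\overline{a(e)}$. We use finite covering graphs, and also the one that is a tree.

Let $0<\eta\leq\eta_0$. For the oriented edges $e$, let $\omega_e$ be independent and uniformly distributed in $\{x\in\bR^d:|x|\leq\eta\}$. Put
\begin{equation*}
    D_e=D_{a(e)}+\omega_e,\qquad \gamma_e(x)=\gamma_{a(e)}(x-\omega_{\bar e})+\omega_e.
\end{equation*}
Then $\gamma_{\bar e}=\gamma_e^{-1}$, the map $\gamma_e$ sends $\widehat{\bR}^d\setminus\operatorname{int}D_{\bar e}$ onto $D_e$, and $\cN_{\eta_0}D_e\subset U_{a(e)}$.

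All paths $\pp=e_1\cdots e_k$ below are non-backtracking. The paths from a given vertex correspond bijectively to the reduced words in $\cA$. We write $\pp'=e_1\cdots e_{k-1}$ and
\begin{equation*}
    \gamma_\pp=\gamma_{e_1}\cdots\gamma_{e_k},\qquad U_\pp=\gamma_{\pp'}(U_{a(e_k)}),\qquad \ell_\pp=\diam U_\pp,
\end{equation*}
where the empty path gives the identity map. If $e_1e_2$ is a path, then $\gamma_{e_1}(U_{a(e_2)})\subset D_{e_1}$. Hence the $U_\pp$ are balls. For two paths from the same vertex, they are nested if one path extends the other, and disjoint otherwise. Define
\begin{equation*}
    \Lambda_e=\bigcap_{k\geq1}\ \bigcup_{\pp=e\,e_2\cdots e_k}U_\pp.
\end{equation*}
Fix a vertex $v_0$, and let $\Lambda$ be the union of the sets $\Lambda_e$ over the edges leaving $v_0$. For a path $\pp=e_1\cdots e_k$ from $v_0$ we have $\Lambda\cap U_\pp=\gamma_{\pp'}(\Lambda_{e_k})$, and the same formula describes $\Lambda_{e_1}\cap U_\pp$ for any path.

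Let $\iota_z(x)=(x-z)/|x-z|^2$, and let $\cF_a$ consist of the identity and the maps $\iota_z$ with $z\in\bigcup_{b\neq a}U_b$. Since
\begin{equation}\label{inv}
    |\iota_z(x)-\iota_z(y)|=\frac{|x-y|}{|x-z||y-z|},
\end{equation}
the maps in $\cF_a$ are uniformly bounded and uniformly bi-Lipschitz on $U_a$.
\begin{lem}\label{lemDist}
    Let $\pp=e_1\cdots e_k$ be a path.\\
    (1) We have $\gamma_{\pp'}=\mathsf s\circ\phi$, where $\phi\in\cF_{a(e_k)}$ and $\mathsf s$ is a similarity of ratio $\approx\ell_\pp$.\\
    (2) If $\pp\qq$ is a longer path, then $\ell_{\pp\qq}\approx\ell_\pp\ell_\qq$ and $\ell_{\pp\qq}\leq(1-c_0)\ell_\pp$ for a constant $c_0>0$.
\end{lem}
\begin{proof}
    Part (1) is trivial for $k=1$. For $k\geq2$, the point $z=\gamma_{\bar e_{k-1}}\cdots\gamma_{\bar e_1}(\infty)$ lies in $D_{\bar e_{k-1}}$, and $\bar e_{k-1}$ and $e_k$ have different labels. Thus $\iota_z\in\cF_{a(e_k)}$. The M\"obius map $\gamma_{\pp'}\circ\iota_z^{-1}$ fixes $\infty$, so it is a similarity. Comparing diameters gives its ratio.

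    For (2), write $U_{\pp\qq}=\gamma_{\pp'}\gamma_{e_k}(U_\qq)$. The map $\gamma_{e_k}$ is uniformly bi-Lipschitz on the ball $U_b$ containing $U_\qq$, so (1) gives $\ell_{\pp\qq}\approx\ell_\pp\ell_\qq$. Also $U_{\pp\qq}\subset\gamma_{\pp'}(D_{e_k})$, which by (1) is at distance $\gtrsim\ell_\pp$ from the boundary of $U_\pp$.
\end{proof}
For $0<r\leq1$, let $Z(r)$ be the set of paths with $\ell_\pp\leq r$ that have no shorter initial segment with this property. We take either the paths from $v_0$ or the paths with a given first edge, according to the context. By Lemma \ref{lemDist}, the balls $U_\pp$ with $\pp\in Z(r)$ are disjoint, have diameter $\approx r$, and cover $\Lambda$ or $\Lambda_e$ respectively.
\begin{lem}\label{lemGroup}
    If $H$ is finite, the maps $\gamma_\pp$, for closed paths $\pp$ at $v_0$, form a Schottky group $\Gamma_{H,\omega}$ with limit set $\Lambda$.
\end{lem}
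\begin{proof}
    Choose a spanning tree. For a vertex $v$, let $g_v=\gamma_{\pp_v}$, where $\pp_v$ is the path in the tree from $v_0$ to $v$. For an edge $e$ from $v$ to $w$ which is not in the tree, put $J_e=g_v(D_e)$ and $s_e=g_v\gamma_eg_w^{-1}$. None of the paths $\pp_ve$ extends another, so the balls $J_e\subset U_{\pp_ve}$ are disjoint. The maps $s_e$ generate the group, $s_{\bar e}=s_e^{-1}$, and $s_e(\widehat{\bR}^d\setminus\operatorname{int}J_{\bar e})=J_e$. Thus the group is Schottky.

    Its limit set is the intersection over $m$ of the union of the balls $s_{f_1}\cdots s_{f_{m-1}}(J_{f_m})$, where $f_1\cdots f_m$ is a reduced word in the edges outside the tree. These balls are exactly the sets $\gamma_{\pp'}(D_{e_k})$ for the paths $\pp$ from $v_0$ whose last edge $e_k$ is outside the tree. Every infinite path contains infinitely many such edges, so the limit set is $\Lambda$.
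\end{proof}
When $\omega=0$, this group is a subgroup of index $|H|$ in $\Gamma_0$.

We call $Y\subset\bR^d$ \textit{$(\alpha,A)$-thin} if, whenever $0<r\leq R$, the part of $Y$ in any ball of radius $R$ can be covered by at most $A(R/r)^\alpha$ balls of radius $r$. This property passes to subsets and is invariant under similarities.
\begin{lem}\label{lemThin}
    Let $0<\kappa<d-\delta_0$ and $\alpha=\delta_0+\kappa$. There are $\eta_1,A_0>0$ such that, for $\eta\leq\eta_1$ and all $H$ and $\omega$, the sets $\Lambda$ and $\Lambda_e$ are $(\alpha,A_0)$-thin and $|\dim\Lambda-\delta_0|\leq\kappa$.
\end{lem}
\begin{proof}
    Let $U^0_\pp$ and $\ell^0_\pp$ correspond to $\omega=0$. They depend only on the labels of $\pp$. Given $m$, we can choose $\eta_1$ so that $1/2\leq\ell_\pp/\ell_\pp^0\leq2$ for all paths of length at most $m$. Cut a path of length $k$ into $\lceil k/m\rceil$ such paths. Lemma \ref{lemDist} gives
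    \begin{equation*}
        |\log(\ell_\pp/\ell^0_\pp)|\leq C(1+k/m),\qquad k\leq C+C\log(1/\ell_\pp),
    \end{equation*}
    with constants independent of $m$. Put $\tau=\kappa/d$. For $m$ large, we get
    \begin{equation}\label{compare}
        \ell_\pp^{1+\tau}\lesssim\ell_\pp^0\lesssim\ell_\pp^{1-\tau}.
    \end{equation}
    By Sullivan's theorem \cite{Sul79}, the limit set of $\Gamma_0$ carries a probability measure $\mu$ which gives mass $\approx r^{\delta_0}$ to each ball of radius $r\leq1$ centered on the limit set. The ball $U_\pp^0$ contains such a ball of radius $\gtrsim\ell_\pp^0$. Thus $\mu(U_\pp^0)\approx(\ell_\pp^0)^{\delta_0}$. The balls $U^0_\pp$ with $\pp\in Z(r)$ are disjoint, so \eqref{compare} gives $\#Z(r)\lesssim r^{-\alpha}$.

    Hence each $\Lambda_e$ is covered by $O(r^{-\alpha})$ balls of radius $r\leq1$. A ball of radius $R\leq1$ meets $O(1)$ of the balls $U_\pp$ with $\pp\in Z(R)$. By Lemma \ref{lemDist}, the part of $\Lambda$ or $\Lambda_e$ in each of them is a uniformly bi-Lipschitz copy of some $\Lambda_{e_k}$, scaled by $R$. This proves thinness for $R\leq1$. The case $R>1$ follows because the sets are bounded. In particular, $\dim\Lambda\leq\alpha$.

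    Finally, define a probability measure on $\Lambda$ by giving $U_\pp$ the mass $\mu(U_\pp^0)$. By \eqref{compare}, every ball of radius $r$ has mass $\lesssim r^{(1-\tau)\delta_0}$. Therefore $\dim\Lambda\geq\delta_0-\kappa$.
\end{proof}

\section{Local uncertainty estimate}\label{secLoc}
Fix $\kappa$, $\alpha$ and $\eta\leq\eta_1$ as in Lemma \ref{lemThin}. From now on, implicit constants may also depend on $\kappa$ and $\eta$. They do not depend on the large parameter $M$ unless we say so.

Let $A=8^dA_0$. For $\sigma>0$, let $\mathcal S_\sigma$ be the class of $f\in L^2(\bR^d)$ whose spectrum lies in $\cN_\sigma Y$ for some $(\alpha,A)$-thin set $Y$, which may depend on $f$. This class is invariant under translations and modulations. For a measurable set $E$, define
\begin{equation*}
    K_\sigma(E)=\sup\Big\{\int_E|f|^2:\ f\in\mathcal S_\sigma,\ \norm{f}_2\leq1\Big\}.
\end{equation*}
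Then $K_\sigma(E)\leq1$, and $K_\sigma(E)$ is monotone in $\sigma$ and $E$ and subadditive in $E$. If $\mathsf s$ is a similarity of ratio $t$, $X$ is compact and $C\geq1$, then
\begin{equation}\label{Kprop}
    K_\sigma(\mathsf sE)=K_{t\sigma}(E),\qquad K_\sigma(\cN_{Cr}X)\lesssim_CK_\sigma(\cN_rX).
\end{equation}
The second property holds because $O_C(1)$ translates of $\cN_rX$ cover $\cN_{Cr}X$.

Fix an integer $L\geq(d+2)/\kappa$. The goal of this section is the following.
\begin{prop}\label{propLoc}
    There is a constant $C_1$ with the following property. If $M$ is sufficiently large and $H$ is finite with girth greater than $C_1\log M$, then with probability at least $1-|H|\exp(-M^{1/L}/2)$ we have
    \begin{equation}\label{local}
        K_1\big(\cN_{1/M}\,\phi(\Lambda_e)\big)\lesssim M^{\alpha-d+\kappa}\qquad\text{for all edges } e\text{ and all }\phi\in\cF_{a(e)}.
    \end{equation}
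\end{prop}
We reduce it to a statement about the tree, where all the choices are independent.
\begin{lem}\label{lemTree}
    Let $H$ be the tree. Fix an edge $e$ and $\phi\in\cF_{a(e)}$, and put $X=\phi(\Lambda_e)$. If $M$ is sufficiently large, independently of $e$ and $\phi$, then $K_1(\cN_{1/M}X)\lesssim M^{\alpha-d+\kappa}$ with probability at least $1-\exp(-M^{1/L})$.
\end{lem}
\begin{proof}[Proof of Proposition \ref{propLoc}]
    By Lemma \ref{lemDist}, there is $m\lesssim\log M$ such that $\ell_\pp\leq1/M$ for all paths of length $m$. Let $\Lambda_e^m$ be the union of the balls $U_\pp$ over the paths of length $m$ with first edge $e$. Then
    \begin{equation*}
        \Lambda_e\subset\Lambda_e^m\subset\cN_{1/M}\Lambda_e.
    \end{equation*}
    If the girth exceeds $2m+1$, these paths lie in a subtree of $H$. Hence $\Lambda_e^m$ has the same distribution as the corresponding set for the tree. By Lemma \ref{lemTree} and \eqref{Kprop}, for fixed $e$ and $\phi$ we have
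    \begin{equation*}
        K_1\big(\cN_{1/M}\,\phi(\Lambda_e^m)\big)\lesssim M^{\alpha-d+\kappa}
    \end{equation*}
    outside an event of probability $\exp(-M^{1/L})$.

    Apply this to every edge, to $\phi=\mathrm{id}$, and to $\phi=\iota_z$ with $z$ in a $1/M$-net of $\bigcup_{b\neq a(e)}U_b$. The total probability of failure is $O(|H|M^d\exp(-M^{1/L}))$. On $U_{a(e)}$, each map in $\cF_{a(e)}$ is within $O(1/M)$ of one of these maps. So \eqref{Kprop} gives \eqref{local}.
\end{proof}
The proof of Lemma \ref{lemTree} uses three lemmas. The first says that, on a fixed set, a small neighborhood of $X$ behaves like a random sample from a larger neighborhood.
\begin{lem}\label{lemSample}
    Let $X$ be as in Lemma \ref{lemTree}. Let $0<r\leq1$, $\Theta\geq2$, $u>0$, and let $E$ be a deterministic Borel set. With probability at least $1-\exp(-u)$,
    \begin{equation}\label{sample}
        |E\cap\cN_{r/\Theta}X|\lesssim\Theta^{\alpha-d}\big(|E\cap\cN_rX|+r^du\big).
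    \end{equation}
\end{lem}
\begin{proof}
    Let $Z=Z(cr)$, formed from the paths with first edge $e$. Here $c>0$ is a constant so small that the disjoint balls $\phi(U_\pp)$, $\pp\in Z$, have diameter at most $r/2$. Their diameters are $\approx r$ and each of them meets $X$. Hence the sets $V_\pp=\cN_{r/\Theta}\,\phi(U_\pp)$ have bounded overlap and lie in $\cN_rX$.

    The ball $U_\pp$ depends only on the variables $\omega_{e_i},\omega_{\bar e_i}$ with $i<k$, where $\pp=e_1\cdots e_k$. So, for each possible value $Z_0$, the event $Z=Z_0$ is determined by the variables attached to the non-final edges of the paths in $Z_0$. We condition on $Z$ and on these variables. This fixes the sets $V_\pp$ and the maps $F_\pp=\phi\circ\gamma_{\pp'}$. Since $H$ is a tree, the sets $\Lambda_{e_k}$ for different $\pp\in Z$ depend on disjoint families of the remaining variables. These variables are still independent and uniform. Thus
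    \begin{equation*}
        X=\bigcup_{\pp\in Z}X_\pp,\qquad X_\pp=F_\pp(\Lambda_{e_k}),
    \end{equation*}
    and the sets $X_\pp$ are conditionally independent.

    By Lemma \ref{lemDist}, $|F_\pp(y)-F_\pp(y')|\approx r|y-y'|$ on $U_{a(e_k)}$. By Lemma \ref{lemThin}, $\Lambda_{e_k}$ is covered by $O(\Theta^\alpha)$ balls of radius $1/\Theta$. Therefore
    \begin{equation*}
        W_\pp:=|E\cap\cN_{r/\Theta}X_\pp|\leq b,\qquad b:=Cr^d\Theta^{\alpha-d}.
    \end{equation*}
    Next, the formula for $\gamma_{e_k}$ shows that $\Lambda^*=\Lambda_{e_k}-\omega_{e_k}$ is independent of $\omega_{e_k}$. For $x\in\bR^d$, the set $J_x=\{y\in U_{a(e_k)}:|F_\pp(y)-x|\leq r/\Theta\}$ has diameter $O(1/\Theta)$. If $x\in\cN_{r/\Theta}X_\pp$, then $x\in V_\pp$ and $\omega_{e_k}\in J_x-\Lambda^*$. The last set has measure $O(\Theta^{\alpha-d})$, and $\omega_{e_k}$ has bounded density. Integrating over $x\in E$, we obtain for the conditional expectations
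    \begin{equation*}
        \sum_{\pp\in Z}\bE W_\pp\lesssim\Theta^{\alpha-d}\sum_{\pp\in Z}|E\cap V_\pp|\lesssim\Theta^{\alpha-d}|E\cap\cN_rX|.
    \end{equation*}
    Finally, $\exp(t)\leq1+2t$ on $[0,1]$, so $\bE\exp(W_\pp/b)\leq\exp(2\bE W_\pp/b)$. By independence and Markov's inequality, $\sum W_\pp\leq2\sum\bE W_\pp+bu$ with conditional probability at least $1-\exp(-u)$. This gives \eqref{sample}.
\end{proof}
The second lemma restricts the size of the spectrum. Fix a Schwartz function $\psi\geq0$ such that $\psi\geq1$ on the unit ball and $\widehat\psi$ is supported in the unit ball.
\begin{lem}\label{lemFreq}
    Let $X$ be compact and $0<r\leq1$. Suppose that $\int_{\cN_rX}|f|^2\leq K\norm{f}_2^2$ for all $f\in\mathcal S_1$ with spectrum in $[0,1/r]^d$. Then $K_1(\cN_rX)\lesssim K$.
\end{lem}
\begin{proof}
    Let $\psi_r=r^{-d}\psi(\cdot/r)$ and $w=\psi_r*\one_{\cN_{2r}X}$. Then $w\gtrsim1$ on $\cN_rX$, and $\widehat w$ is supported in $|\xi|\leq1/r$. Given $f\in\mathcal S_1$ and $j\in\bZ^d$, define $f_j$ by restricting $\widehat f$ to the cube $r^{-1}(j+[0,1)^d)$. We have $\int f_j\overline{f_l}\,w=0$ unless the two cubes touch. Hence
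    \begin{equation*}
        \int_{\cN_rX}|f|^2\lesssim\sum_j\int|f_j|^2w=\sum_j\int\psi_r(y)\int_{y+\cN_{2r}X}|f_j|^2\,dx\,dy.
    \end{equation*}
    Cover $y+\cN_{2r}X$ by $O(1)$ translates of $\cN_rX$, and apply the hypothesis to modulated translates of $f_j$. The right side is then $\lesssim K\sum_j\norm{f_j}_2^2=K\norm{f}_2^2$.
\end{proof}
The third lemma is a form of Maurey's empirical method. Fix a ball $B_0$ that contains $\cN_1\phi(U_a)$ for all $a\in\cA$ and $\phi\in\cF_a$.
\begin{lem}\label{lemMaurey}
    For $M$ large and each integer $k\geq1$, there is a family $\cQ_k$ of at most $M^{C_2k}$ continuous functions with the following property. If $f$ has spectrum in $[0,M]^d$ and $\|\widehat f\|_1\leq1$, then for some $Q\in\cQ_k$,
    \begin{equation*}
        \sup_{B_0}|f-Q|\lesssim(k^{-1}\log M)^{1/2}+M^{-d-1}.
    \end{equation*}
    The constant $C_2$ depends only on $d$.
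\end{lem}
\begin{proof}
    Let $\cQ_k$ consist of the functions
    \begin{equation}\label{empirical}
        \frac1k\sum_{l=1}^k\zeta_l\exp(2\pi i\xi_l\cdot x),\qquad \xi_l\in[0,M]^d,\quad|\zeta_l|\leq1,
    \end{equation}
    with $\xi_l\in M^{-d-1}\bZ^d$ and $\zeta_l\in M^{-d-1}(\bZ+i\bZ)$. We may assume $f\neq0$. Choose $\xi_1,\dots,\xi_k$ independently with density $|\widehat f|/\|\widehat f\|_1$, and let $\zeta_l=\|\widehat f\|_1\widehat f(\xi_l)/|\widehat f(\xi_l)|$. Each term of the sum in \eqref{empirical} then has expectation $f(x)$ and modulus at most $1$.

    By Hoeffding's inequality \cite{Hoe63} and a union bound, there is a choice for which \eqref{empirical} differs from $f$ by $O((k^{-1}\log M)^{1/2})$ at all points of an $M^{-d-2}$-net of $B_0$. Both functions are $O(M)$-Lipschitz. Passing from the net to $B_0$, and rounding $\xi_l$ and $\zeta_l$ toward zero, adds an error $O(M^{-d-1})$.
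\end{proof}
\begin{proof}[Proof of Lemma \ref{lemTree}]
    Let $\Theta=M^{1/L}$. For $0\leq j\leq L$, put
    \begin{equation*}
        r_j=\Theta^{-j},\qquad X_j=\cN_{r_j}X\subset B_0,\qquad S_j=r_j^{\alpha-d}K_1(X_j).
    \end{equation*}
    Then $S_0\leq1$. We will show that, outside an event of probability $\exp(-\Theta)$,
    \begin{equation}\label{recursion}
        S_{j+1}\lesssim S_j+\Theta^{d+1}(\log M)^2,\qquad0\leq j<L.
    \end{equation}
    Since $L$ is fixed, this gives $S_L\lesssim\Theta^{d+2}\leq M^\kappa$, which is the claim.

    Fix $j$. If $Y$ is $(\alpha,A)$-thin, then $\cN_1Y\cap[0,1/r_{j+1}]^d$ has measure at most $n:=Cr_{j+1}^{-\alpha}$, where we take $C\geq1$. Note that $n\lesssim M^d$. For each power of two $\lambda\in[1,\sqrt n]$, let
    \begin{equation*}
        k=\lceil n\Theta/\lambda^2\rceil,\qquad\text{so that}\qquad\Theta\leq k\leq2n\Theta/\lambda^2.
    \end{equation*}
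    Apply Lemma \ref{lemSample} with $r=r_j$ and $u=(C_2+1)k\log M$ to each of the deterministic sets
    \begin{equation*}
        E_Q=\{x\in B_0:\sqrt n\,|Q(x)|>3\lambda/4\},\qquad Q\in\cQ_k.
    \end{equation*}
    The probability that \eqref{sample} fails for some $Q$ is at most $M^{-k}\leq M^{-\Theta}$. There are $O(\log M)$ pairs $(j,\lambda)$. So for large $M$, all of these inequalities hold outside an event of probability $\exp(-\Theta)$. We assume that they do.

    Let $f\in\mathcal S_1$ have spectrum in $[0,1/r_{j+1}]^d$ and $\norm{f}_2\leq1$. By the Cauchy--Schwarz inequality, $\norm{f}_\infty\leq\|\widehat f\|_1\leq\sqrt n$. For each $\lambda$, Lemma \ref{lemMaurey} applied to $f/\sqrt n$ gives $Q\in\cQ_k$ with
    \begin{equation*}
        \sup_{B_0}|f-\sqrt n\,Q|\leq C\lambda(\Theta^{-1}\log M)^{1/2}+CM^{-1}\leq\lambda/4,
    \end{equation*}
    provided that $M$ is large. Thus $\{|f|>\lambda\}\cap B_0\subset E_Q\subset\{|f|>\lambda/2\}$. By \eqref{sample},
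    \begin{equation*}
        \lambda^2|X_{j+1}\cap\{|f|>\lambda\}|\lesssim\Theta^{\alpha-d}\Big(\lambda^2|X_j\cap\{|f|>\lambda/2\}|+r_j^dn\Theta\log M\Big).
    \end{equation*}
    We sum over $\lambda$. The part of $X_{j+1}$ where $|f|\leq1$ contributes at most $|X_{j+1}|\lesssim r_{j+1}^{d-\alpha}$, by Lemma \ref{lemThin}. Therefore
    \begin{equation*}
    \begin{split}
        \int_{X_{j+1}}|f|^2&\lesssim r_{j+1}^{d-\alpha}+\Theta^{\alpha-d}\Big(\int_{X_j}|f|^2+r_j^dn\Theta(\log M)^2\Big)\\
        &\lesssim r_{j+1}^{d-\alpha}\big(S_j+\Theta^{\alpha+1}(\log M)^2\big).
    \end{split}
    \end{equation*}
    Since $\alpha<d$, Lemma \ref{lemFreq} now gives \eqref{recursion}.
\end{proof}

\section{Global uncertainty estimate}\label{secGlob}
The rest of the argument is deterministic. Assume that $3\kappa<d-\delta_0$, and put
\begin{equation}\label{beta}
    \beta=\frac{d-\alpha}{2}-\kappa>0.
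\end{equation}
\begin{prop}\label{propGlob}
    Suppose that \eqref{local} holds with $M$ sufficiently large. Then, whenever $0<r\leq1/\sigma\leq1$,
    \begin{equation}\label{global}
        \norm{f}_{L^2(\cN_r\Lambda)}\lesssim_M(r\sigma)^\beta\norm{f}_2\qquad\forall f\in\mathcal S_\sigma.
    \end{equation}
\end{prop}
\begin{proof}
    Let $0<\ell\leq1/(2\sigma)$. We claim that
    \begin{equation}\label{step}
        K_\sigma(\cN_{\ell/M}\Lambda)\lesssim M^{\alpha-d+\kappa}K_\sigma(\cN_\ell\Lambda),
    \end{equation}
    with a constant independent of $M$, $\ell$ and $\sigma$.

    Let $Z=Z(c\ell)$, formed from the paths from $v_0$, where $c>0$ is a small constant. For $\pp\in Z$, Lemma \ref{lemDist} shows that $\Lambda\cap U_\pp=\mathsf s(\phi(\Lambda_{e_k}))$. Here $\phi\in\cF_{a(e_k)}$, and $\mathsf s$ is a similarity of ratio $t$ with $t\approx\ell$ and $t\leq\ell$. Put $E_\pp=\cN_{\ell/M}(\Lambda\cap U_\pp)$. By \eqref{Kprop} and \eqref{local},
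    \begin{equation}\label{window}
        K_{1/\ell}(E_\pp)\leq K_{1/t}(E_\pp)\lesssim K_1\big(\cN_{1/M}\,\phi(\Lambda_{e_k})\big)\lesssim M^{\alpha-d+\kappa}.
    \end{equation}

    Choose $x_\pp\in\Lambda\cap U_\pp$ and let $\psi_\pp(x)=\psi((x-x_\pp)/(2\ell))$. Then $\psi_\pp\geq1$ on $E_\pp$. If $f\in\mathcal S_\sigma$, then $f\psi_\pp\in\mathcal S_{1/\ell}$, because $\sigma+1/(2\ell)\leq1/\ell$. Applying \eqref{window} to each $f\psi_\pp$, we obtain
    \begin{equation}\label{sumwindow}
        \int_{\cN_{\ell/M}\Lambda}|f|^2\leq\sum_{\pp\in Z}\int_{E_\pp}|f\psi_\pp|^2\lesssim M^{\alpha-d+\kappa}\int|f|^2\sum_{\pp\in Z}\psi_\pp^2.
    \end{equation}
    The balls $U_\pp$ are disjoint and have diameter $\approx\ell$. So, for given $x$ and $j\in\bZ^d$, there are $O(1)$ paths with $x-x_\pp\in\ell(j+[0,1)^d)$. If there is at least one, then $x\in\ell j+\cN_{\ell\sqrt d}\Lambda$. Hence
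    \begin{equation*}
        \sum_{\pp\in Z}\psi_\pp^2\lesssim\sum_{j\in\bZ^d}(1+|j|)^{-d-1}\one_{\ell j+\cN_{\ell\sqrt d}\Lambda}.
    \end{equation*}
    Inserting this into \eqref{sumwindow} and using \eqref{Kprop} proves \eqref{step}.

    If $M$ is large, the constant in \eqref{step} is at most $M^\kappa$. Then $K_\sigma(\cN_{\ell/M}\Lambda)\leq M^{-2\beta}K_\sigma(\cN_\ell\Lambda)$. Starting from $\ell=1/(2\sigma)$ and the trivial bound $K_\sigma\leq1$, we get
    \begin{equation*}
        K_\sigma\big(\cN_{M^{-j}/(2\sigma)}\Lambda\big)\leq M^{-2\beta j}\qquad\forall j\geq0.
    \end{equation*}
    Since $K_\sigma(\cN_r\Lambda)$ is monotone in $r$, this implies \eqref{global}.
\end{proof}

\section{The hyperbolic phase}\label{secPhase}
\begin{prop}\label{propPhase}
    If \eqref{global} holds, then the limit set of $\Gamma_{H,\omega}$ satisfies the fractal uncertainty principle with exponent $\beta$.
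\end{prop}
In this section, constants may depend on everything except $h$ and the functions being estimated. We may assume that $h$ is small.

If $y,y'\in\bS^d$ correspond to $x,x'\in\bR^d$ under stereographic projection, then
\begin{equation*}
    |y-y'|=2|x-x'|(1+|x|^2)^{-1/2}(1+|x'|^2)^{-1/2}.
\end{equation*}
So the kernels $|y-y'|^{2i/h}$ and $|x-x'|^{2i/h}$ differ by unimodular functions of one variable. Near the compact set $\Lambda$, the two metrics and the two measures are comparable. It therefore suffices to prove \eqref{FUP} for the operator
\begin{equation*}
    Tv(x)=h^{-d/2}\int_{\bR^d}\exp(i\Phi(x,y)/h)\chi(x,y)v(y)\,dy,\qquad\Phi(x,y)=2\log|x-y|,
\end{equation*}
where $\chi\in C_c^\infty(\bR^d\times\bR^d)$ is supported away from the diagonal.

By a partition of unity, we may assume that $\chi$ is supported in a product of balls $B_1\times B_2$ with the following property. On the product $2B_1\times2B_2$ of the concentric doubles, $|x-y|$ is positive and varies by a factor of at most $\sqrt2$. We have $\nabla_x\Phi(x,y)=-2\iota_x(y)$, so $\det\partial_x\partial_y\Phi\neq0$ by \eqref{inv}. H\"ormander's $L^2$ theorem for oscillatory integral operators with nondegenerate mixed Hessian \cite{Hor73} then gives
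\begin{equation}\label{Hor}
    \norm{T}_{L^2\to L^2}\lesssim1.
\end{equation}

Fix $0<\tau<1/8$ and $C_0>0$, and put
\begin{equation*}
    r=C_0h^{1-\tau},\qquad\ell=h^{1/2},\qquad\sigma=h^{-1/2-\tau}.
\end{equation*}
For small $h$, we have $r\leq1/\sigma\leq\ell$.
\begin{lem}\label{lemPhase}
    If $v\in L^2(\bR^d)$ is supported in $\cN_{3\ell}\Lambda$, then
    \begin{equation*}
        \norm{Tv}_{L^2(\cN_r\Lambda)}\lesssim(r\sigma)^\beta\norm{Tv}_{L^2(\cN_{3\ell}\Lambda)}+h^d\norm{v}_2.
    \end{equation*}
    The same estimate holds for $T^*$.
\end{lem}
\begin{proof}
    Let $\{x_\nu\}$ be a maximal $\ell$-separated subset of $\Lambda$. Choose a smooth function $0\leq\varphi\leq1$ which equals $1$ on $|z|\leq2$ and is supported in $|z|\leq3$. Put
    \begin{equation*}
        u_\nu(x)=\varphi((x-x_\nu)/\ell)\,Tv(x).
    \end{equation*}
    The balls of radius $2\ell$ around the points $x_\nu$ cover $\cN_r\Lambda$. The supports of the cutoffs have bounded overlap and lie in $\cN_{3\ell}\Lambda$. Thus
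    \begin{equation}\label{overlap}
        \norm{Tv}_{L^2(\cN_r\Lambda)}^2\leq\sum_\nu\norm{u_\nu}_{L^2(\cN_r\Lambda)}^2,\qquad\sum_\nu\norm{u_\nu}_2^2\lesssim\norm{Tv}_{L^2(\cN_{3\ell}\Lambda)}^2.
    \end{equation}

    Fix $\nu$ with $u_\nu\neq0$, so that $x_\nu\in2B_1$. Define
    \begin{equation*}
        \xi_\nu(y)=\frac{\nabla_x\Phi(x_\nu,y)}{2\pi h},\qquad Y_\nu=\xi_\nu(\Lambda\cap2B_2).
    \end{equation*}
    By \eqref{inv} and the choice of $B_1$ and $B_2$, there is $m\approx1/h$ such that
    \begin{equation*}
        m|y-y'|\leq|\xi_\nu(y)-\xi_\nu(y')|\leq2m|y-y'|\qquad\forall y,y'\in2B_2.
    \end{equation*}
    We check that $Y_\nu$ is $(\alpha,A)$-thin. The part of $Y_\nu$ in a ball of radius $R$ comes from a subset of $\Lambda$ lying in a ball of radius $2R/m$. For $R'\leq R$, that subset is covered by $A_0(8R/R')^\alpha$ balls of radius $R'/(4m)$. The image of each piece has diameter at most $R'$. Since $8^\alpha A_0\leq A$, the claim follows.

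    We next locate the spectrum of $u_\nu$. For $|z|\leq3$ and $y\in B_2$, Taylor's formula gives
    \begin{equation*}
        h^{-1}\Phi(x_\nu+\ell z,y)=h^{-1}\Phi(x_\nu,y)+2\pi\ell z\cdot\xi_\nu(y)+\Psi_\nu(z,y).
    \end{equation*}
    Because $\ell^2=h$, each derivative of $\Psi_\nu$ in $z$ is bounded uniformly in $h$, $\nu$ and $y$. Substitute $x=x_\nu+\ell z$ in the Fourier integral and integrate by parts in $z$. For every $N$, we get
    \begin{equation*}
        |\widehat{u_\nu}(\xi)|\lesssim_N\int_{B_2}|v(y)|\big(1+\ell|\xi-\xi_\nu(y)|\big)^{-N}dy.
    \end{equation*}
    If $y\in B_2\cap\supp v$, then $\xi_\nu(y)$ is within distance $O(h^{-1/2})$ of $Y_\nu$, and this is less than $\sigma/2$. Hence $\ell|\xi-\xi_\nu(y)|\geq h^{-\tau}/2$ for $\xi\notin\cN_\sigma Y_\nu$. Taking $N$ large and using Minkowski's inequality, we find that the $L^2$ norm of $\widehat{u_\nu}$ outside $\cN_\sigma Y_\nu$ is $O(h^{2d}\norm{v}_2)$.

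    The remaining part of $u_\nu$ belongs to $\mathcal S_\sigma$. So \eqref{global} gives
    \begin{equation*}
        \norm{u_\nu}_{L^2(\cN_r\Lambda)}\lesssim(r\sigma)^\beta\norm{u_\nu}_2+h^{2d}\norm{v}_2.
    \end{equation*}
    There are $O(h^{-d/2})$ indices $\nu$, and \eqref{overlap} proves the estimate for $T$. Since $\Phi$ is symmetric, $v\mapsto\overline{T^*\overline v}$ is an operator of the same form as $T$, with $B_1$ and $B_2$ exchanged. This proves the estimate for $T^*$.
\end{proof}
\begin{proof}[Proof of Proposition \ref{propPhase}]
    Let $P$ and $P'$ denote multiplication by the indicators of $\cN_r\Lambda$ and $\cN_{3\ell}\Lambda$ respectively. We apply Lemma \ref{lemPhase} first to $T$ and then to $T^*$. Together with \eqref{Hor}, this gives
    \begin{equation*}
        \norm{PTP}\lesssim(r\sigma)^\beta\norm{P'TP}+h^d,\qquad\norm{P'TP}=\norm{PT^*P'}\lesssim(r\sigma)^\beta+h^d.
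    \end{equation*}
    Since $r\sigma=C_0h^{1/2-2\tau}$ and $\beta<d$, we conclude that $\norm{PTP}\lesssim h^{\beta(1-4\tau)}$. As $\tau$ is arbitrarily small, \eqref{FUP} holds with $\rho=1-\tau$.
\end{proof}

\section{Proofs of Theorem \ref{M1} and Corollary \ref{M2}}\label{secProof}
\begin{proof}[Proof of Theorem \ref{M1}]
    Take $\kappa=\epsilon/2$ and $\eta\leq\eta_1$. Part (1) holds for every $\omega$ by Lemmas \ref{lemGroup} and \ref{lemThin}. These lemmas also give $\alpha\leq\delta+2\kappa$. So the exponent in \eqref{beta} satisfies
    \begin{equation*}
        \beta\geq\frac{d-\delta}{2}-\epsilon.
    \end{equation*}
    Let $M=\exp(g/(2C_1))$, so that $g>C_1\log M$. If $c$ is small and $g\geq1/c$, then $M$ is large enough for Propositions \ref{propLoc} and \ref{propGlob}, and $M^{1/L}/2\geq\exp(cg)$. Hence \eqref{local} holds with the stated probability. Propositions \ref{propGlob} and \ref{propPhase} then give (2), and Theorem \ref{DZ} gives (3).
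\end{proof}
\begin{proof}[Proof of Corollary \ref{M2}]
    Every $\delta_0\in(0,1)$ is the dimension of the limit set of some Schottky group $\Gamma_0$ acting on $\bH^2$, for example that of a three-funnel surface (see \cite{Bor16}). It remains to find suitable graphs, and we use the construction of Margulis \cite{Mar82}.

    Embed the free group $\Gamma_0$, as an abstract group, in $SL_2(\bZ)$. For a prime $p$, let $H_p$ be the Cayley graph of its image in $SL_2(\bZ/p\bZ)$, with edges labeled by $\cA$. This is a covering graph with $|H_p|\leq p^3$. A nonempty reduced word of length $k$ gives a matrix different from the identity, with entries at most $C^k$ in absolute value. It stays different from the identity modulo $p$ when $C^k+1<p$. Thus the girth of $H_p$ is $\gtrsim\log p$.

    Apply Theorem \ref{M1} with a sufficiently small number in place of $\epsilon$. The probability in that theorem tends to $1$ as $p\to\infty$, and any successful $\omega$ gives the required surface.
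\end{proof}

\end{document}
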